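\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathscr H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\usepackage{mathrsfs}

\begin{document}

\title{Partial Regularity of Weak Inverse Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that weak inverse mean curvature flow is smooth at almost every time. More precisely, let $u$ be any weak solution on an open subset of a Riemannian $n$-manifold. Then, for all $t$ outside a set of Hausdorff dimension at most $1/2$, the function $u$ is smooth with non-zero gradient near every point of $\{u=t\}$, apart from a set of dimension at most $n-8$. The exponent $1/2$ is optimal. If $n\le 7$ and the level sets are compact, then the flow is singular exactly when it jumps or contains a degenerate minimal piece, and the singular times form a closed set of dimension at most $1/3$. The proof is based on a local $\eps$-regularity theorem, which needs no star-shapedness and no assumption on the curvature of the ambient manifold.
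\end{abstract}

\maketitle

\section{Introduction}

A family of hypersurfaces moves by inverse mean curvature flow if its outward speed is $1/H$. Gerhardt \cite{Ge} and Urbas \cite{Ur} proved that star-shaped mean convex hypersurfaces in $\R^n$ evolve smoothly for all time. In general the classical flow breaks down. In their proof of the Riemannian Penrose inequality, Huisken and Ilmanen \cite{HI01} replaced it by the level sets of a weak solution of
\begin{equation}\label{imcf}
\Div\left(\frac{\nabla u}{|\nabla u|}\right)=|\nabla u|.
\end{equation}
Weak solutions are only Lipschitz, and the flow may jump over regions of positive volume. For $n\le7$ the hypersurfaces $\partial\{u<t\}$ are $C^{1,\alpha}$ by \cite{HI01}, and Heidusch \cite{He} obtained $C^{1,1}$ estimates for them.

Higher regularity requires a positive lower bound for $H$, and such bounds have come from star-shapedness. In this way Huisken and Ilmanen \cite{HI08} showed that the weak flow in $\R^n$ is eventually smooth, and Shi and Zhu \cite{SZ} treated asymptotically hyperbolic $3$-manifolds. Smoothness is also the key step in the construction of constant mean curvature surfaces by Mazurowski and Zhu, who proved the following.

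\begin{theorem}[{\cite[Theorems 1.5 and 1.8]{MZ}}]\label{thm:MZ}
In an asymptotically flat or asymptotically hyperbolic $3$-manifold, the weak flow emerging from a point $p$ is smooth up to any given time, provided $p$ lies far enough out in the end.
\end{theorem}

All of these results concern flows which are close to a flow of spheres. They leave open the basic regularity problem for \eqref{imcf}.

\begin{question}\label{question}
Is an arbitrary weak inverse mean curvature flow smooth at most times? If so, what causes the singularities?
\end{question}

\subsection{The main theorem and its proof}
Let $u$ be a weak solution of \eqref{imcf} on an open subset $\Omega$ of a smooth Riemannian manifold $(M^n,g)$, $n\ge2$. Let $\Reg(u)$ be the open set of points near which $u$ is smooth and $\nabla u\ne0$. There the level sets move by the classical flow, with $H=|\nabla u|>0$.

\begin{theorem}\label{thm:main}
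Let $u$ be any weak solution on $\Omega$.
\begin{itemize}
\item[(a)] For all $t$ outside a set of $\sigma$-finite $\mathcal H^{1/2}$-measure, the set $\{u=t\}\setminus\Reg(u)$ has Hausdorff dimension at most $n-8$, and it is empty if $n\le7$. In particular, $\nabla u=0$ almost everywhere on $\Omega\setminus\Reg(u)$.
\item[(b)] Let $n\le7$ and let $\mathcal K\subset\Omega$ be compact. Then the compact set $u(\mathcal K\setminus\Reg(u))$ can be covered by $C\tau^{-1/2}$ intervals of length $\tau$, for every $\tau\in(0,1)$.
\item[(c)] For every $n\ge2$ there is a weak solution on a slab in $\R^n$ for which the set of $t$ with $\mathcal H^{n-1}(\{u=t\}\setminus\Reg(u))>0$ has Hausdorff dimension $1/2$.
\end{itemize}
\end{theorem}

To our knowledge, it was not known before whether a general weak solution has a single smooth level set. The statement resembles the theorems of Leray \cite{Le} and Caffarelli--Kohn--Nirenberg \cite{CKN} for the Navier--Stokes equations. It follows from a local criterion: a flat piece of the flow is smooth unless it sweeps out a volume of order $\sqrt\tau$ in time $\tau$. We write points of $\R^n$ as $(x,y)\in\R^{n-1}\times\R$, and $B_r$ is a ball in $\R^{n-1}$.

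\begin{theorem}\label{thm:eps}
There are $\eps,c>0$, depending only on $n$, with the following property. Let $g$ be a smooth metric on $B_4\times(-4,4)$ with $\|g-g_{euc}\|_{C^2}\le\eps$, and let $u$ be a weak solution there with $|\nabla u|\le1$. Suppose that for some $T\in\R$ and $\tau>0$
\begin{itemize}
\item[(i)] $u<T-2\tau$ on $\{y<-\eps\}$ and $u>T+2\tau$ on $\{y>\eps\}$;
\item[(ii)] $\vol\{|u-T|\le\tau\}\le\eps\sqrt\tau$.
\end{itemize}
Then $u$ is smooth and $|\nabla u|\ge c\sqrt\tau$ on $\{|x|<1/8,\ |u-T|<\tau/8\}$.
\end{theorem}

The hypotheses are stable under uniform convergence, which gives the following.

\begin{corollary}\label{cor:stable}
Let $g_j\to g$ in $C^2_{loc}(\Omega)$, and let $u_j$ be weak solutions for $g_j$ which are locally uniformly Lipschitz and converge locally uniformly to $u$. Then every compact subset of $\Reg(u)$ lies in $\Reg(u_j)$ for large $j$.
\end{corollary}

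\begin{rem}
As $p\to\infty$, the flows in Theorem \ref{thm:MZ} converge after recentering to the radial solution in $\R^3$ or $\mathbb H^3$; see \cite[Corollary 2.6 and Section 3.2]{MZ} and \cite[Proposition 7.2]{HI01}. Hence Corollary \ref{cor:stable}, applied to these flows and to their rescalings at $p$, recovers the smoothness on which the sweep-outs of \cite{MZ} rely.
\end{rem}

Let us explain the proof of Theorem \ref{thm:eps}. The level sets are graphs $y=f(x,t)$, where $f$ is increasing in $t$ and possibly discontinuous. The equation is close to $f_t\cdot(-\Delta f)=1$. We need a Lipschitz bound in $t$, and the difficulty is that the equation loses uniform ellipticity both where the flow is fast and where it is slow.

We therefore study the largest amount $\ell$ by which $f(x,t)-f(x,s)$ exceeds $K(t-s)$. At a maximum of this excess the speed equals $K$ at both times, so the equation is uniformly elliptic exactly where we use it. After a sup-convolution, the excess becomes a subsolution of a uniformly parabolic equation.

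If we increase $K$ by a factor $1+\delta$, then for each $x$ the excess must dip below its bound for a fraction of the time comparable to $\delta$. The weak Harnack inequality of Krylov and Safonov \cite{KS} then reduces $\ell$ by a definite factor. Since $\ell$ decays geometrically, we can afford a summable sequence of $\delta$'s, and in the limit the excess vanishes. Using ellipticity only at contact points is in the spirit of Savin's small perturbation theorem \cite{Sa}, although we do not assume that $f$ is close to a smooth solution.

\subsection{Flows of compact hypersurfaces}
Suppose now that $n\le7$, and that $u^{-1}([a,b])$ is compact for all $[a,b]$ in an open interval $I$. This holds, with $I=(0,\infty)$, for the proper solutions of the initial value problem in \cite{HI01}. We call $T\in I$ \emph{singular} if $\{u=T\}\not\subset\Reg(u)$, and a \emph{jump time} if $\vol\{u=T\}>0$.

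If $T$ is not a jump time, then $\Sigma_T=\{u=T\}$ is a closed hypersurface of class $W^{2,p}$ for all $p<\infty$, with bounded mean curvature $H\ge0$. We call it \emph{degenerate} if there is a non-zero $w\in W^{1,2}(\Sigma_T)$ such that
\begin{equation}\label{degenerate}
Hw=0\ \text{ a.e.}\qquad\text{and}\qquad Q(w):=\int_{\Sigma_T}|\nabla w|^2-\big(|A|^2+\Ric(\nu,\nu)\big)w^2\le0 .
\end{equation}
In other words, the minimal part of $\Sigma_T$ is not strictly stable. The next theorem answers the second half of Question \ref{question}.

\begin{theorem}\label{thm:closed}
In this setting, $T\in I$ is singular if and only if $T$ is a jump time or $\Sigma_T$ is degenerate. The singular times form a relatively closed subset of $I$ of Hausdorff dimension at most $1/3$.
\end{theorem}

\begin{rem}
The singular times can be uncountable. For a warped product $dr^2+\lambda(r)^2g_{S^{n-1}}$ with $\lambda$ smooth and strictly increasing, they are the critical values of $u=(n-1)\log\lambda$, which may form a Cantor set. We do not know whether the exponent $1/3$ is optimal.
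\end{rem}

\subsection{Organization of the paper}
Section \ref{sec:visc} shows that weak solutions are viscosity solutions of a graphical equation. Section \ref{sec:eps} proves Theorem \ref{thm:eps}. In Section \ref{sec:partial} we deduce Theorem \ref{thm:main}(a),(b) and Corollary \ref{cor:stable}. Section \ref{sec:closed} proves Theorem \ref{thm:closed}, and the appendix contains the example for Theorem \ref{thm:main}(c).

\section{Weak solutions and the graphical equation}\label{sec:visc}

\subsection{Weak solutions}
Following \cite{HI01}, a locally Lipschitz function $u$ is a weak solution if
\begin{equation}\label{weak}
\int|\nabla u|-|\nabla v|\le\int(v-u)|\nabla u|
\end{equation}
for every locally Lipschitz $v$ with $\{v\ne u\}\Subset\Omega$. By \cite[Lemma 1.1]{HI01}, each set $\{u<t\}$ minimizes
\begin{equation}\label{J}
\Per(E)-\int_E|\nabla u|
\end{equation}
under compactly supported changes. Passing to the limit, so does $\{u\le t\}$.

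These sets are therefore almost minimizers of perimeter, with constants controlled by the local Lipschitz constant of $u$. Let $\partial E$ denote the support of the perimeter measure. We use the following standard facts about such sets \cite{Ta,Ma}.
\begin{itemize}
\item[(A1)] Any sequence of them subconverges in $L^1_{loc}$ to an almost minimizer, and the boundaries converge locally in Hausdorff distance.
\item[(A2)] If $\partial E$ lies in a sufficiently thin slab in a cylinder and $E$ fills one side, then in a smaller cylinder $\partial E$ is a graph with uniformly bounded $C^{1,1/4}$ norm.
\item[(A3)] Outside a closed singular set of dimension at most $n-8$, which is empty for $n\le7$, $\partial E$ is a $C^{1,\alpha}$ hypersurface. It has bounded weak mean curvature, so this regular part is $W^{2,p}$ for all $p<\infty$.
\end{itemize}

The next lemma is a local form of the comparison argument in \cite[Theorem 2.2]{HI01}.

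\begin{lemma}\label{lem:touch}
Let $v$ be smooth near $p$ with $\nabla v(p)\ne0$, and put $H_v=\Div(\nabla v/|\nabla v|)$. If $u-v$ has a local minimum at $p$, then $H_v\le|\nabla v|$ at $p$. If it has a local maximum, then $H_v\ge|\nabla v|$ at $p$.
\end{lemma}

\begin{proof}
We may make the extremum strict. For a minimum, add a constant to $v$ so that $U=\{v>u\}$ is a small neighborhood of $p$, on which $0<v-u\le\sigma$. The divergence theorem, and then \eqref{weak} for $\max\{u,v\}$, give
\[
\int_U(v-u)H_v\le\int_U|\nabla u|-|\nabla v|\le\int_U(v-u)|\nabla u| .
\]
Applying the second inequality to $v-s$ and integrating over $s>0$, we get
\[
\int_U(v-u)(|\nabla u|-|\nabla v|)\le\frac\sigma2\int_U(v-u)|\nabla u|.
\]
So $\int_U(v-u)H_v\le(1-\sigma/2)^{-1}\int_U(v-u)|\nabla v|$. Let $\sigma\to0$.

For a maximum, take $U=\{u>v\}$ instead. Now
\[
\int_U(u-v)|\nabla u|\le\int_U|\nabla v|-|\nabla u|\le\int_U(u-v)H_v .
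\]
Integrating the second inequality over the shifts $v+s$ gives
\[
\int_U(u-v)(|\nabla v|-|\nabla u|)\le\frac12\int_U(u-v)^2H_v .
\]
Hence $\int_U(u-v)|\nabla v|\le\int_U(u-v)\big(1+\frac{u-v}2\big)H_v$, and we conclude as before.
\end{proof}

\subsection{The graphical equation}
From here to the end of Section \ref{sec:eps} we assume the hypotheses of Theorem \ref{thm:eps}, with $\eps$ small. Constants $C$ and $c$ depend only on $n$. Note that (i) and $|\nabla u|\le1$ force $\tau\le\eps$.

Let $I=(T-2\tau,T+2\tau)$. By (A2) and interpolation, for $t\in I$ the sets $\{u<t\}$ and $\{u\le t\}$ agree over $B_2$, up to null sets, with the subgraphs of functions $f^-(\cdot,t)\le f^+(\cdot,t)$ satisfying
\begin{equation}\label{graph}
|f^\pm|\le\eps,\qquad|Df^\pm|\le10^{-2},\qquad\|f^\pm(\cdot,t)\|_{C^{1,1/4}}\le C .
\end{equation}
Here $D$ is the derivative in $x$. We have $f^+(x,s)\le f^-(x,t)$ for $s<t$. The function $f^+$ is right continuous in $t$ and $f^-$ is left continuous. Hence $f^+$ is upper semicontinuous, $f^-$ is lower semicontinuous, and by the continuity of $u$,
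\[
u(x,y)=t\iff f^-(x,t)\le y\le f^+(x,t).
\]

The mean curvature of the graph of a smooth function $\phi$, with respect to the upward normal, equals $W\cH[\phi]$, where $W=|dy-d\phi|_g$ and
\[
\cH[\phi]=-a^{ij}(x,\phi,D\phi)\phi_{ij}+b(x,\phi,D\phi).
\]
For $|D\phi|\le1$ the matrix $a$ is uniformly elliptic, and $a,b$ are uniformly Lipschitz.

If $\phi(x,t)$ is smooth with $\phi_t>0$, define $v$ by $y=\phi(x,v(x,y))$. Then $|\nabla v|=W/\phi_t$. If $\phi\ge f^+$ then $u\ge v$, and if $\phi\le f^-$ then $u\le v$. So Lemma \ref{lem:touch} gives, at a contact point with $\phi_t>0$,
\begin{equation}\label{visc}
\begin{aligned}
\cH[\phi]&\le1/\phi_t&&\text{if $\phi$ touches $f^+$ from above},\\
\cH[\phi]&\ge1/\phi_t&&\text{if $\phi$ touches $f^-$ from below}.
\end{aligned}
\end{equation}

We have no bound on second derivatives, so we compare two level sets by doubling variables. For $0<\ell\le1$, $x\in\bar B_1$ and $x'\in\bar B_{3/2}$, put
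\[
G_\ell(x,t,x',s)=f^+(x,t)-f^-(x',s)-\frac{|x-x'|^2}{2\ell}.
\]
By \eqref{graph},
\begin{equation}\label{G}
G_\ell(x,t,x',s)\le f^+(x,t)-f^-(x,s)+10^{-4}\ell,
\end{equation}
and any maximizer in $x'$ satisfies $|x-x'|\le\ell/50$. We write $\cP^\pm$ for Pucci's extremal operators. Their ellipticity constants depend only on $n$ and may change from line to line.

\begin{lemma}\label{lem:double}
Let $\alpha,\beta,\phi$ be smooth. Suppose that
\[
G_\ell(x,t,x',s)-\alpha(t)+\beta(s)-\phi(x)
\]
has a local maximum, subject to $s\le t$, at a point where $G_\ell>\ell/8$, $\alpha'(t)>0$ and $\beta'(s)>0$. Then at that point
\[
\frac1{\beta'(s)}-\frac1{\alpha'(t)}\le\cP^+(D^2\phi)+C\left(\ell+\frac{G_\ell^2+|D\phi|^2}{\ell}\right).
\]
\end{lemma}

\begin{proof}
If $s>t$, then $G_\ell\le10^{-4}\ell$ by \eqref{G}. So the point is also an unconstrained local maximum. Apply the theorem on sums \cite[Theorem 3.2]{CIL} to the functions $f^+-\alpha-\phi$ of $(x,t)$ and $f^--\beta$ of $(x',s)$, and keep the spatial blocks of the resulting matrices. We obtain $X,Y$ with
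\[
X\zeta\cdot\zeta-Y\zeta'\cdot\zeta'\le\frac3\ell|\zeta-\zeta'|^2\quad\text{for all }\zeta,\zeta',
\]
such that, by \eqref{visc},
\[
-\tr\big(a_1(X+D^2\phi)\big)+b_1\le\frac1{\alpha'},\qquad-\tr(a_2Y)+b_2\ge\frac1{\beta'} .
\]
Here $a_1,b_1$ are evaluated at $(x,f^+(x,t),\xi+D\phi)$ and $a_2,b_2$ at $(x',f^-(x',s),\xi)$, where $\xi=(x-x')/\ell$. Both gradients have norm at most $10^{-2}$. The distance between the two arguments is at most $d=C(\ell+G_\ell+|D\phi|)$. Therefore
\[
\tr(a_1X)-\tr(a_2Y)\le\frac3\ell\big|a_1^{1/2}-a_2^{1/2}\big|^2\le\frac{Cd^2}\ell,\qquad|b_1-b_2|\le Cd .
\]
Subtracting the two inequalities proves the lemma.
\end{proof}

\section{The $\eps$-regularity theorem}\label{sec:eps}

This section is devoted to Theorem \ref{thm:eps}, whose proof appears at the end. We use two estimates for continuous non-negative viscosity sub- and supersolutions, with a constant $k\ge0$.

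The first is the local maximum principle \cite[Theorem 4.8]{CC}. If $\cP^+(D^2v)\ge-k$ in $B_\rho$, then
\begin{equation}\label{lmp}
v(0)\le C\rho^{1-n}\int_{B_\rho}v+C\rho^2k .
\end{equation}
The second is the weak Harnack inequality \cite{KS,Wa}. There is $q=q(n)>0$ such that, if $v_t-\cP^-(D^2v)\ge-k$ in $B_2\times(-4,0]$, then
\begin{equation}\label{harnack}
\left(\int_{B_1\times(-3,-1)}v^q\right)^{1/q}\le C\big(v(0,0)+k\big).
\end{equation}

\subsection{From volume to displacement}

\begin{lemma}\label{lem:sup}
Given $\eta>0$, if $\eps$ is small enough depending on $n$ and $\eta$, then
\[
f^+(x,T+\tau/2)-f^-(x,T-\tau/2)\le\eta\sqrt\tau\qquad\text{for }|x|\le1/2 .
\]
\end{lemma}

\begin{proof}
Let $h=f^+(\cdot,T+\tau)-f^-(\cdot,T-\tau)$, so that $\int_{B_1}h\le2\eps\sqrt\tau$. Put
\[
S(r)=\max_{\bar B_r}\big(f^+(\cdot,T+r\tau)-f^-(\cdot,T-r\tau)\big)\in(0,1].
\]
Fix $1/2\le r<r'\le1$ and $K>0$, and write $S=S(r')$ and $J=[T-r'\tau,T+r'\tau]$.

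Let $\alpha(t)=Kt+\pi_+(t)$, where $\pi_+$ is smooth and non-decreasing, vanishes for $t\le T+r\tau$, and equals $S$ at the right end of $J$. Let $\beta(s)=Ks-\pi_-(s)$, where $\pi_-(s)=\pi_+(2T-s)$. For $x\in\bar B_{r'}$ define the continuous function
\[
\Psi(x)=\max\big\{G_S(x,t,x',s)-\alpha(t)+\beta(s):\ x'\in\bar B_{3/2},\ s\le t\text{ in }J\big\}.
\]
By \eqref{G} we have $\Psi\le\min\{h,S\}+10^{-4}S$. Also $S(r)\le\max_{\bar B_r}\Psi+2K\tau$.

Where $\Psi>S/4$, the maximizing times are interior to $J$, and $S/4<G_S\le2S$ at the maximizer. Since $\alpha',\beta'\ge K$, Lemma \ref{lem:double} shows that
\[
\cP^+(D^2\Psi)+\frac CS|D\Psi|^2\ge-\frac1K-CS\qquad\text{on }\{\Psi>S/4\}
\]
in the viscosity sense. For a large constant $A=A(n)$, the function
\[
v=S\big(e^{A(\Psi-S/4)_+/S}-1\big)
\]
therefore satisfies $\cP^+(D^2v)\ge-C(K^{-1}+S)$ in $B_{r'}$. Moreover $(\Psi-S/4)_+\le v\le Ch$.

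Let $\theta>0$ be small. Apply \eqref{lmp} on balls of radius $\theta(r'-r)$ centered in $\bar B_r$, with $K=\theta/\sqrt\tau$. This gives
\[
S(r)\le\tfrac12S(r')+C\theta\sqrt\tau+C\theta^{1-n}(r'-r)^{1-n}\eps\sqrt\tau .
\]
The usual absorption lemma \cite[Lemma 6.1]{Gi} yields $S(1/2)\le C(\theta+\theta^{1-n}\eps)\sqrt\tau$. Choose first $\theta$ and then $\eps$.
\end{proof}

\subsection{Decay of the excess}
For a closed cylinder $Z=\bar B_r\times J\subset\bar B_1\times I$ and $K>0$, define the excess
\[
e(K,Z)=\max\big\{f^+(x,t)-f^-(x,s)-K(t-s):\ x\in\bar B_r,\ s\le t\text{ in }J\big\}.
\]
It vanishes exactly when $f^+=f^-$ on $Z$ and this function is $K$-Lipschitz in $t$. Set $\gamma=1-10^{-3}$.

\begin{proposition}\label{prop:decay}
There is $N=N(n)$ with the following property. Let $0<\delta\le1/2$ and $0<\ell\le1$, and suppose that $e(K,Z)\le\ell$ and $K\ell\le\delta^N$. Then
\[
e\big((1+\delta)K,Z'\big)\le\gamma\ell,
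\]
where $Z'$ is obtained from $Z$ by reducing the radius by $\delta^{-N}\sqrt{K\ell}$ and removing an interval of length $\delta^{-N}\ell/K$ from each end of $J$.
\end{proposition}

\begin{proof}
Put
\[
L=(1+\delta)K,\qquad\sigma=\frac\ell{\delta K},\qquad\rho=L\sqrt\sigma .
\]
Then $\ell/L\le\sigma/3$ and $\rho^2\le3K\ell/\delta$. For $(x,t),(x,\theta)\in Z$ define
\begin{align*}
E(x,t)&=\max_{s\le t}\big(f^+(x,t)-f^-(x,s)-L(t-s)\big),\\
\Phi(x,\theta)&=\max_{x',\ s\le t}\left(G_\ell(x,t,x',s)-L(t-s)-\frac{L^2(t-\theta)^2}{32\ell}\right),
\end{align*}
where all times range over $J$. Then $E\le\ell$, the function $\Phi$ is continuous, and by \eqref{G}
\begin{equation}\label{PhiE}
E(x,\theta)\le\Phi(x,\theta)\le\max_t\left(E(x,t)-\frac{L^2(t-\theta)^2}{32\ell}\right)+10^{-4}\ell .
\end{equation}
Let $Z_k$ be obtained from $Z$ by reducing the radius by $2k\rho$ and removing $5k\sigma$ from each end of $J$. We proceed in three steps.

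\medskip
{\it Step 1. On $Z_1\cap\{\Phi>\ell/2\}$ we have, in the viscosity sense,}
\begin{equation}\label{sub}
\Phi_\theta\le L^2\left(\cP^+(D^2\Phi)+\frac C\ell|D\Phi|^2+\frac{C\ell}{\delta^2}\right).
\end{equation}

Let $\phi$ touch $\Phi$ from above at such a point $(x,\theta)$, and let $(t,x',s)$ realize $\Phi(x,\theta)$. Since $e(K,Z)\le\ell$,
\[
\frac\ell2<(1+10^{-4})\ell-\delta K(t-s)-\frac{L^2(t-\theta)^2}{32\ell}.
\]
Hence $t-s<\sigma$ and $|t-\theta|<6\ell/L\le2\sigma$. So $s$ and $t$ are interior to $J$, and $\ell/2<G_\ell\le K\sigma+2\ell\le C\ell/\delta$.

Varying $\theta$ alone, we find
\[
\phi_\theta=\frac{L^2(t-\theta)}{16\ell},\qquad\text{so that}\qquad|\phi_\theta|\le\frac L2 .
\]
Now fix $\theta$ and apply Lemma \ref{lem:double} with $\alpha(t)=Lt+L^2(t-\theta)^2/(32\ell)$ and $\beta(s)=Ls$. We have $\alpha'=L+\phi_\theta$, and therefore
\[
\frac{\phi_\theta}{L(L+\phi_\theta)}\le\cP^+(D^2\phi)+\frac C\ell|D\phi|^2+\frac{C\ell}{\delta^2}.
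\]
Since $L+\phi_\theta\in[L/2,3L/2]$, this proves \eqref{sub}.

\medskip
{\it Step 2. For every $x\in\bar B_r$ and every interval $[t_1-2\sigma,t_1]\subset J$, we have
\begin{equation}\label{dip}
\Phi(x,\theta)\le\left(\gamma-8\cdot10^{-4}\right)\ell
\end{equation}
for all $\theta$ in a subinterval of length at least $\delta\sigma/6$.}

\smallskip
Let $t_*$ minimize the lower semicontinuous function $f^-(x,s)-Ls$ over $s\in J$, $s\le t_1$. If $s<t_1-\sigma$, then
\[
f^-(x,t_1)-f^-(x,s)-L(t_1-s)\le\ell-\delta K(t_1-s)<0 .
\]
Hence $t_*\ge t_1-\sigma$. For $t<t_*$ we have $f^+(x,t)\le f^-(x,t_*)$, and the choice of $t_*$ gives
\[
E(x,t)\le L(t_*-t).
\]
Take $\theta$ with $\ell/(4L)\le t_*-\theta\le\ell/(2L)$. These $\theta$ fill an interval of length $\ell/(4L)\ge\delta\sigma/6$. If $|t-\theta|<\ell/(4L)$, then $E(x,t)\le3\ell/4$. For all other $t$, the penalty in \eqref{PhiE} is at least $\ell/512$. Thus $\Phi(x,\theta)\le(1-\frac1{512}+10^{-4})\ell$, which implies \eqref{dip}.

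\medskip
{\it Step 3. Iteration of the weak Harnack inequality.}

\smallskip
Let $S_k=\max_{Z_k}\Phi$, and suppose that $k\ge1$ and $S_k\ge\gamma\ell$. For a large constant $A=A(n)$ put
\[
v=1-\exp\left(\frac A\ell\big(\max\{\Phi,\ell/2\}-S_k\big)\right).
\]
On $Z_k$ we have $v\ge0$. By \eqref{sub}, also $v_\theta-L^2\cP^-(D^2v)\ge-CL^2/\delta^2$. Moreover $v\ge c$ wherever \eqref{dip} holds.

If $(x,\theta)\in Z_{k+1}$, then $B_{2\rho}(x)\times(\theta-4\sigma,\theta]\subset Z_k$. Rescale space by $\rho$ and time by $\sigma$, noting that $L^2\sigma=\rho^2$. By \eqref{harnack}, Step 2 and Fubini's theorem,
\[
c\,\delta^{1/q}\le v(x,\theta)+C\rho^2/\delta^2\le v(x,\theta)+C\delta^{N-3}.
\]
For $N$ large we obtain $v\ge c\,\delta^{1/q}$ on $Z_{k+1}$, and hence $S_{k+1}\le S_k-c\,\delta^{1/q}\ell$.

Since $S_1\le2\ell$, we reach $S_k<\gamma\ell$ for some $k\le C\delta^{-1/q}$. Then $e(L,Z_k)\le\gamma\ell$ by \eqref{PhiE}. Finally $Z'\subset Z_k$ if $N$ is large enough.
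\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
Let $\delta_j=(j+2)^{-2}$ and $C_0=\sum_{j\ge0}\delta_j^{-N}\gamma^{j/2}<\infty$. Set
\[
Z=\bar B_{1/2}\times[T-\tau/2,T+\tau/2],\qquad\ell=\eta\sqrt\tau,\qquad K=4C_0\ell/\tau .
\]
Then $K\ell=4C_0\eta^2$. Choose $\eta=\eta(n)$ so that $C_0\sqrt{2K\ell}\le1/4$. By Lemma \ref{lem:sup}, we have $e(K,Z)\le\ell$ for small $\eps$.

Apply Proposition \ref{prop:decay} repeatedly, with
\[
\ell_j=\gamma^j\ell,\qquad K_j=K\prod_{i<j}(1+\delta_i)\le2K .
\]
The condition $K_j\ell_j\le\delta_j^N$ holds because $2C_0K\ell\le1$. In total the radius decreases by at most $C_0\sqrt{2K\ell}\le1/4$, and each end of the time interval moves by at most $C_0\ell/K=\tau/4$. Thus the excess $e(2K,\cdot)$ vanishes on $\bar B_{1/4}\times[T-\tau/4,T+\tau/4]$. On this cylinder $f^+=f^-=:f$, and since $|\nabla u|\le1$,
\begin{equation}\label{bilip}
\tfrac12(t-s)\le f(x,t)-f(x,s)\le2K(t-s)\qquad\text{for }s\le t .
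\end{equation}

By \eqref{graph} and \eqref{bilip}, $Df$ is H\"older continuous in $(x,t)$. Let $\Gamma:\R\to\R$ be the $C^1$ convex function which equals $1/z$ on $[1/(2K),2]$ and is affine on each side of this interval. By \eqref{visc} and \eqref{bilip}, $f$ is a viscosity solution of
\[
f_t=\Gamma\big(-\tilde a^{ij}(x,t)f_{ij}+\tilde b(x,t)\big),
\]
where $\tilde a=a(x,f,Df)$ and $\tilde b=b(x,f,Df)$ are H\"older continuous. This equation is uniformly parabolic and convex in $D^2f$. The Evans--Krylov and Schauder estimates for viscosity solutions \cite{Wa} show that $f$ is $C^{2,\alpha}$ in the parabolic sense in the interior.

Hence $f_t\cH[f]=1$ holds classically, and $f$ is smooth by bootstrapping. By the implicit function theorem $u$ is smooth, and $|\nabla u|\ge c/K\ge c\sqrt\tau$.
\end{proof}

\section{Partial regularity and stability}\label{sec:partial}

We return to a weak solution $u$ on an arbitrary open set $\Omega$. Equation \eqref{imcf} is invariant under scaling of the metric, so Theorem \ref{thm:eps} can be applied in small coordinate cylinders.

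\begin{lemma}\label{lem:seq}
Let $p_j\to p\in\Omega$, $T_j=u(p_j)$ and $\tau_j\to0^+$. Suppose that, in some neighborhood $U$ of $p$, the sets $\{u<T_j\}$ converge in $L^1$ to $E$, and
\[
\vol\big(U\cap\{|u-T_j|\le3\tau_j\}\big)=o(\sqrt{\tau_j}).
\]
Then $p\in\partial E$. If $p$ is a regular point of $\partial E$, then $p_j\in\Reg(u)$ for large $j$.
\end{lemma}

\begin{proof}
Both $\{u<T_j-3\tau_j\}$ and $\{u\le T_j+3\tau_j\}$ converge to $E$. Suppose $p\notin\partial E$. By (A1) and the continuity of $u$, either $u\le T_j-3\tau_j$ or $u\ge T_j+3\tau_j$ on a fixed neighborhood of $p$, for large $j$. This contradicts $u(p_j)=T_j$.

If $p$ is regular, choose a small cylinder around $p$ in which, after scaling, $\|g-g_{euc}\|_{C^2}\le\eps$, $|\nabla u|\le1$, and $\partial E\subset\{|y|<\eps/2\}$ with $E$ below. By (A1), hypothesis (i) of Theorem \ref{thm:eps} holds for $T_j,\tau_j$ when $j$ is large. Hypothesis (ii) holds by assumption.
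\end{proof}

For $U\Subset\Omega$, let $\mu_U$ be the push-forward of the volume measure on $U$ under $u$. It is a finite measure on $\R$. We use the standard density estimate: for $a>0$, the set of $T$ with $\limsup_{\tau\to0}\tau^{-a}\mu_U([T-\tau,T+\tau])>0$ has $\sigma$-finite $\mathcal H^a$-measure.

\begin{proof}[Proof of Theorem \ref{thm:main}(a),(b)]
Exhaust $\Omega$ by countably many open sets $U\Subset\Omega$. For all $T$ outside a set of $\sigma$-finite $\mathcal H^{1/2}$-measure, we have $\mu_U([T-\tau,T+\tau])=o(\sqrt\tau)$ for each such $U$. For these $T$, apply Lemma \ref{lem:seq} to constant sequences $p_j=p\in\{u=T\}$. It shows that $\{u=T\}\setminus\Reg(u)$ is contained in the singular set of $\partial\{u<T\}$. Now (a) follows from (A3) and the coarea formula.

For (b), take an open set $U$ with $\mathcal K\subset U\Subset\Omega$. We claim that there are $c,\tau_0>0$ such that
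\[
\mu_U([T-\tau,T+\tau])\ge c\sqrt\tau\qquad\text{for all }T\in u(\mathcal K\setminus\Reg(u)),\ \tau\le\tau_0 .
\]
Otherwise, by (A1), we find $p_j\in\mathcal K\setminus\Reg(u)$ and $\tau_j$ as in Lemma \ref{lem:seq}. This is impossible, since $\partial E$ has no singular points when $n\le7$.

Consequently any disjoint family of such intervals has at most $C\tau^{-1/2}$ members. Doubling the intervals of a maximal family gives the required cover.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Let $p\in\Reg(u)$ and $T=u(p)$. Choose a small cylinder around $p$ with axis in the direction of $\nabla u(p)$. After scaling, $\|g_j-g_{euc}\|_{C^2}\le\eps$ and $|\nabla u_j|\le1$ for large $j$, while $\partial_yu>0$ and $\{u=T\}\subset\{|y|<\eps/2\}$.

The volume of $\{|u-T|\le2\tau\}$ is $O(\tau)$. So for a small fixed $\tau$, hypotheses (i) and (ii) hold for $u_j$ when $j$ is large. Theorem \ref{thm:eps} then shows that $\Reg(u_j)$ contains a fixed neighborhood of $p$.
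\end{proof}

\section{Singular times of flows of compact hypersurfaces}\label{sec:closed}

In this section we prove Theorem \ref{thm:closed}. Fix $T\in I$ which is not a jump time. Constants may now depend on $u$ and $T$.

The first part of the proof of Lemma \ref{lem:seq} shows that $\Sigma_T=\partial\{u<T\}$. Choose a smooth collar $P\times(-a,a)$, with $P$ closed, in which $\Sigma_T$ is a graph and $\{u<T\}$ lies below. By (A1) and (A2), for $t$ near $T$ the boundaries of $\{u<t\}$ and $\{u\le t\}$ are graphs $f^\mp(\cdot,t)$ over $P$. They converge in $C^1$ to $f(\cdot,T)$ as $t\to T$.

The area of a graph is $\int_PF(x,f,Df)$, where $F(x,y,\xi)$ is smooth, positive, and strictly convex in $\xi$. Its first and second variations are given by
\begin{align*}
h&=-\Div F_\xi+F_y,\\
\cQ_f(\varphi)&=\int_PF_{\xi\xi}(D\varphi,D\varphi)+2\varphi F_{\xi y}\cdot D\varphi+F_{yy}\varphi^2 .
\end{align*}
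Here $h$ is the mean curvature times the volume density of the collar. Since the level sets minimize \eqref{J}, the functions $h^\pm(\cdot,t)$ of the graphs $f^\pm(\cdot,t)$ are non-negative and uniformly bounded. They converge weakly to $h(\cdot,T)$ as $t\to T$.

The normal speed of the vertical variation $\varphi$ is $\varphi/W$, with $W=|dy-df|_g$. By the second variation formula, $\cQ_f(\varphi)-Q(\varphi/W)$ is the integral of $H\varphi$ times a term of size $O((1+|A|)|\varphi|+|D\varphi|)$. This extends to $f\in W^{2,p}$ and $\varphi\in W^{1,2}$ by approximation. Thus
\begin{equation}\label{QQ}
\cQ_f(\varphi)=Q(\varphi/W)\qquad\text{whenever }h\varphi=0\text{ a.e.}
\end{equation}
The advantage of $\cQ_f$ is that it depends continuously on $f\in C^1$.

\subsection{Non-degenerate level sets are smooth}

\begin{lemma}\label{lem:coercive}
Suppose $\Sigma_T$ is not degenerate. There is $c>0$ such that, for all $t$ near $T$ and all $f$ which are $C^1$-close to $f(\cdot,T)$,
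\begin{equation}\label{coercive}
\cQ_f(\varphi)+\frac1c\left(\int_Ph^\pm(\cdot,t)|\varphi|\right)^2\ge c\,\|\varphi\|_{W^{1,2}}^2\qquad\text{for all }\varphi .
\end{equation}
Moreover, no time near $T$ is a jump time.
\end{lemma}

\begin{proof}
If \eqref{coercive} fails, there are $t_j\to T$, $f_j\to f(\cdot,T)$ and $\varphi_j\ge0$ with $\|\varphi_j\|_{W^{1,2}}=1$, such that $\limsup\cQ_{f_j}(\varphi_j)\le0$ and $\int h^\pm(\cdot,t_j)\varphi_j\to0$. A weak limit $\varphi$ is non-zero because $F_{\xi\xi}$ is positive definite. It satisfies $h(\cdot,T)\varphi=0$ and $\cQ_{f(\cdot,T)}(\varphi)\le0$. By \eqref{QQ}, $\Sigma_T$ is degenerate, a contradiction.

For $t$ near $T$ let $\varphi=f^+(\cdot,t)-f^-(\cdot,t)\ge0$. The function $u$ is constant between the two graphs. So inward variations in \eqref{J} show that $h^+=0$ on $\{\varphi>0\}$. Hence, by \eqref{coercive},
\[
c\|\varphi\|^2_{W^{1,2}}\le\int_0^1\cQ_{f^-+\sigma\varphi}(\varphi)\,d\sigma=\int_P(h^+-h^-)\varphi\le0,
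\]
and $\varphi=0$.
\end{proof}

The next estimate is modeled on the $L^p$ estimates for $1/H$ in \cite{HI08}, with \eqref{coercive} in place of star-shapedness. We arrange the iteration as in Alikakos \cite{Al}.

\begin{lemma}\label{lem:speed}
Suppose $\Sigma_T$ is not degenerate. If $s<t^*$ are close to $T$ and $[s,t^*)$ contains no singular time, then $f_t\le C(t-s)^{-1/2}$ on $P\times(s,t^*)$.
\end{lemma}

\begin{proof}
The equation reads $hf_t=F$, and $\partial_th$ is the operator of $\cQ_f$ applied to $f_t$. For $p>0$ put
\[
v=\sqrt{t-s}\,f_t,\qquad\varphi=v^{1+p/2},\qquad Y_p(t)=\int_PFv^p=(t-s)^{p/2}\int_PF^{p+1}h^{-p}.
\]
Differentiating the last expression gives
\begin{align*}
(t-s)Y_p'={}&\frac p2Y_p-p\left[\cQ_f(\varphi)-\frac{p^2}{(p+2)^2}\int F_{\xi\xi}(D\varphi,D\varphi)\right]\\
&+(p+1)\sqrt{t-s}\int v^p(F_yv+F_\xi\cdot Dv).
\end{align*}
Fix $t_1\in(s,t^*)$. Since $Y_p(s)=0$, we have $Y_p'\ge0$ at a time where $Y_p$ attains its maximum on $[s,t_1]$. At that time
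\begin{equation}\label{maxtime}
\cQ_f(\varphi)-\frac{p^2}{(p+2)^2}\int F_{\xi\xi}(D\varphi,D\varphi)\le C\Big(1+\frac1p\Big)\int v^p+v^{p/2}(\varphi+|D\varphi|).
\end{equation}
Let $Z_p=\max\{1,\sup_{[s,t_1]}\int v^p\}$.

First take $p=p_0$ small. We have $\int h\varphi=\sqrt{t-s}\int Fv^{p_0/2}$. So \eqref{coercive} and \eqref{maxtime} give $\int v^{p_0+2}\le C\int v^{p_0}$ at the time of the maximum. By H\"older's inequality, $Z_{p_0}\le C$.

Next take $p\ge4$. Since $1-p^2/(p+2)^2\ge1/p$, inequality \eqref{maxtime} gives
\[
\int|D\varphi|^2\le Cp^2\Big(1+\int\varphi^2\Big).
\]
Nash's inequality on $P$ then yields $\int\varphi^2\le Cp^{n-1}(1+\int\varphi)^2$. Therefore
\[
Z_p^{1/p}\le(Cp^{n-1})^{1/p}\,Z_{p/2+1}^{1/(p/2+1)} .
\]
For $p=4$, interpolating $Z_3$ between $Z_{p_0}$ and $Z_4$ gives $Z_4\le C$. Iterating along $p=2^k+2$ gives $v\le C$ on $P\times[s,t_1]$, with $C$ independent of $t_1$.
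\end{proof}

\begin{proposition}\label{prop:nondeg}
If $\Sigma_T$ is not degenerate, then $T$ is not singular.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:main}, there is a non-singular time $s<T$ as close to $T$ as we like. The singular times form a closed set. Suppose that there is a first singular time $t^*\in(s,T]$.

By Lemma \ref{lem:coercive}, $f^+=f^-=f$ is continuous near $t^*$. By Lemma \ref{lem:speed}, $f_t$ is bounded as $t\uparrow t^*$. The parabolic estimates at the end of Section \ref{sec:eps} are then uniform up to time $t^*$. So $\psi=f(\cdot,t^*)$ is smooth and $\cH[\psi]>0$.

Choose $K$ so that $\cH[\psi+z]>1/K$ for all small constants $z$, and take $t_2>t^*$ close to $t^*$. For $\sigma>0$, consider
\[
f(x,t)-\psi(x)-K(t-t^*)-\frac\sigma{t_2-t}\qquad\text{on }P\times[t^*,t_2).
\]
A positive maximum would be attained at some $t>t^*$, and it would contradict \eqref{visc}. Letting $\sigma\to0$, we get $f\le\psi+K(t-t^*)$ on $P\times[t^*,t_2)$.

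Thus $\vol\{|u-t^*|\le\tau\}=O(\tau)$. By Lemma \ref{lem:seq}, $t^*$ is not singular, which is a contradiction.
\end{proof}

\subsection{Degenerate level sets move fast}

\begin{proposition}\label{prop:fast}
If $\Sigma_T$ is degenerate, then for every small $\kappa>0$ there is $c>0$ such that
\[
\vol\{|u-T|\le\tau\}\ge c\,\tau^{1/(3-3\kappa)}\qquad\text{for all small }\tau .
\]
\end{proposition}

\begin{proof}
Let $w\ge0$ minimize $Q$ among the functions with $Hw=0$ and $\|w\|_{L^2}=1$. Then $Q(w)\le0$. The functions $(w-k)_+$ are admissible variations, and $|A|^2\in L^p$ for all $p<\infty$. So De Giorgi's iteration shows that $w$ is bounded.

The hypersurface $\Sigma_T$ is $C^{1,1-\kappa}$. Mollifying it at a small scale $s$, we get a smooth hypersurface $P_s$ with second fundamental form $O(s^{-\kappa})$. In the Fermi coordinates of $P_s$, the hypersurface $\Sigma_T$ is a graph $f$ with $|f|\le Cs^{2-\kappa}$ and $|Df|\le Cs^{1-\kappa}$. In these coordinates
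\[
F=J\sqrt{1+\gamma^{ij}\xi_i\xi_j},
\]
where $\gamma_{ij}(x,y)$ is the metric of the parallel hypersurface and $J$ is its area density. By the Jacobi equation, the $k$-th derivatives of $J$ and $\gamma^{ij}$ in $y$ are $O(s^{-k\kappa})$ for $k\le3$ and $|y|\le Cs$.

Put $\varphi=Ww$. It is bounded in $L^\infty\cap W^{1,2}$ uniformly in $s$. It satisfies $h\varphi=0$, and $\cQ_f(\varphi)\le0$ by \eqref{QQ}. We compare $\cQ_{f+\sigma\varphi}$ with $\cQ_f$ for $0\le\sigma\le s$.

We have $F_{\xi\xi}\le J\gamma^{-1}$ for all $\xi$, while $F_{\xi\xi}\ge(1-Cs^{2-2\kappa})J\gamma^{-1}$ at $\xi=Df$. So $F_{\xi\xi}$ increases by a factor of at most $1+Cs^{1-\kappa}$. The coefficients $F_{\xi y}$ and $F_{yy}$ change by at most $Cs^{1-3\kappa}(1+|D\varphi|)$. Hence $\cQ_{f+\sigma\varphi}(\varphi)\le Cs^{1-3\kappa}$.

The first variation $\int h\varphi$ vanishes, so the area of the graph of $f+s\varphi$ exceeds that of $\Sigma_T$ by at most $Cs^{3-3\kappa}$. Since $\{u<T\}$ minimizes \eqref{J}, it follows that
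\[
\int_{P_s}\int_f^{f+s\varphi}|\partial_yu|\,dy\,dx\le Cs^{3-3\kappa}.
\]
There is $c_0>0$, independent of $s$, such that $\{\varphi>c_0\}$ has measure at least $c_0$. On half of this set the inner integral is at most $C's^{3-3\kappa}$. Therefore $\vol\{|u-T|\le C's^{3-3\kappa}\}\ge cs$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
At a non-singular time there is no jump and $H>0$, so $\Sigma_T$ is not degenerate. The converse is Proposition \ref{prop:nondeg}. The singular times form a closed set because $\Reg(u)$ is open and $u$ is proper over $I$.

There are at most countably many jump times. By Proposition \ref{prop:fast} and the density estimate of Section \ref{sec:partial}, the other singular times form a set of dimension at most $1/(3-3\kappa)$. Let $\kappa\to0$.
\end{proof}

\appendix
\section{A weak solution with a large set of singular times}

We prove Theorem \ref{thm:main}(c). Taking products with $\R^{n-2}$, we may assume $n=2$. We use the calibration principle of \cite{HI01}: if a vector field $X$ satisfies
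\begin{equation}\label{calib}
|X|\le1,\qquad X\cdot\nabla u=|\nabla u|,\qquad\Div X=|\nabla u|,
\end{equation}
then $u$ is a weak solution. Indeed, \eqref{weak} follows by integrating $|\nabla v|\ge X\cdot\nabla v$ by parts.

\subsection{The building block}
For convex curves, inverse mean curvature flow is the linear equation $\psi_t=\psi_{\theta\theta}+\psi$ for the support function. Let $\Gamma_t$ be the flow of the segment $[-2,2]\times\{0\}$. Its radius of curvature, at the point with normal $(\sin\theta,\cos\theta)$, is
\[
4e^t\sum_{k\in\mathbb Z}(4\pi t)^{-1/2}e^{-(\theta-k\pi)^2/4t}.
\]
For small $t$, the upper part of $\Gamma_t$ over $|x|\le1$ corresponds to $|\theta|\le C\sqrt t$. It is a concave graph whose height, slope and curvature are at most $C\sqrt t$.

Fix a small constant $a>0$. For small $\delta>0$ let $\tau=a\delta^2$. On the block $(-1,1)\times[0,\delta]$, let $u=t$ on $\Gamma_t$ for $0\le t\le\tau$, and let $u=\tau$ on the region $U$ above $\Gamma_\tau$. Below $\Gamma_\tau$, let $X$ be the unit normal of the curves.

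To define $X$ on $U$, let $\zeta$ be the signed arclength from $x=0$ on $\Gamma_\tau$, and let $\zeta(x,\delta)=x$ on the top edge. On $\Gamma_\tau$ we have $|\zeta-x|\le C\tau$. The distance from a point of $\Gamma_\tau$ with abscissa $x$ to a point $(x',\delta)$ is at least $|x-x'|+\delta^2/20$. Also $\Gamma_\tau$ is a shortest path in $\bar U$. So for small $a$, the function $\zeta$ is $1$-Lipschitz for the intrinsic distance of $\bar U$, and it extends to $U$ with $|\nabla\zeta|\le1$.

Put $X=(-\zeta_y,\zeta_x)$ on $U$. This field is divergence free, and its normal component is $1$ along $\Gamma_\tau$ and along the top edge. Hence \eqref{calib} holds in the block, and $X\cdot\partial_y=1$ on its top and bottom edges.

\subsection{Stacking the blocks}
Let $\mathcal C\subset\R$ be the symmetric Cantor set of measure zero which has $2^{k-1}$ gaps of length $\delta_k=c\,2^{-k}k^{-2}$ in generation $k$, with $c$ small. Place a block in each gap. On $(-1,1)\times\mathcal C$, let $u(x,y)$ be the sum of the numbers $a\delta^2$ over the gaps below $y$. Shift the values of $u$ in each block accordingly, extend $u$ by constants above and below, and put $X=\partial_y$ outside the blocks.

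Then $u$ is Lipschitz on $(-1,1)\times\R$. The field $X-\partial_y$ has no flux through the horizontal edges of any block, so \eqref{calib} holds on the whole slab.

Each point of $(-1,1)\times\mathcal C$ is a limit of points near which $u$ is constant, so it does not belong to $\Reg(u)$. The values of $u$ on this set form a symmetric Cantor set whose $2^k$ intervals of generation $k$ have length comparable to $4^{-k}k^{-4}$. This set has Hausdorff dimension $1/2$. Together with part (a), this proves Theorem \ref{thm:main}(c).

\end{document}
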